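\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Critical strength of logarithmic chemotaxis]{On blow up in the logarithmic Keller--Segel system and the critical strength of chemotaxis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that classical solutions of the fully parabolic Keller--Segel system with logarithmic sensitivity can blow up in finite time. This happens in every smooth bounded domain and for every strength of chemotaxis $0<\chi<1$, once the dimension $d$ is large. The critical strength has order $d^{-1/2}$. Thus Winkler's condition $\chi<\sqrt{2/d}$ for global existence is optimal up to a constant factor, and in high dimensions the critical strength is not $\frac{d}{d-2}$. We reduce the self-similar problem to a dimension-free system by rescaling, and find a travelling pulse of that system by shooting.
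\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We study the Keller--Segel system with logarithmic sensitivity
\begin{equation}
\label{ks}
\left\{
\begin{array}{l}
\partial_t u=\Delta u-\chi\,{\rm div}\,(u\nabla\log v),\\[1mm]
\partial_t v=\Delta v-v+u,
\end{array}
\right.
\qquad \partial_\nu u=\partial_\nu v=0 \text{ on }\partial\Omega,
\end{equation}
in a smooth bounded domain $\Omega\subset\mathbb R^d$, $d\geq 3$. Here $u$ is the density of cells, $v$ is the concentration of the signal, and $\chi>0$ is the strength of chemotaxis. Smooth positive initial data give rise to a unique local classical solution, which continues for as long as $u$ stays bounded. Define the critical strength by
$$
\chi_*(\Omega):=\inf\{\chi>0 \mid \text{some classical solution of \eqref{ks} blows up in finite time}\}.
$$
Two questions about \eqref{ks} have remained open:

\smallskip

1) whether blow up occurs at all, and

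\smallskip

2) how large $\chi_*$ is.

\medskip

The following is known.

\begin{enumerate}[label=(\alph*)]
\item Winkler \cite{W1} proved that all solutions are global if $\chi<\sqrt{2/d}$, and Fujie \cite{F} proved that they are bounded. The range was enlarged slightly by Lankeit \cite{La} for $d=2$ and by Le \cite{Le} in higher dimensions.

\item Global weak solutions exist if $\chi<\sqrt{\frac{d+2}{3d-4}}$ \cite{W1}. Global generalized solutions exist if $\chi<\frac{d}{d-2}$ and $d\geq4$ \cite{LW}. These ranges do not shrink to zero as $d\to\infty$.

\item In the parabolic-elliptic simplification of \eqref{ks}, radial solutions are global if $\chi<\frac{2}{d-2}$ and can blow up if $\chi>\frac{2d}{d-2}$ \cite{NS}.

\item The value $\frac{d}{d-2}$ also appears in the limit where the cells relax infinitely fast \cite{FS,W2}. It has been the natural candidate for $\chi_*$.
\end{enumerate}

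Our use of form-bounds follows Kinzebulatov's work \cite{K} on particle systems. There the strength of a singular attraction is measured by the form-bound of the drift, the exponent in the $L^p$ energy method is chosen according to this form-bound, and the argument is arranged so that its conditions survive as the dimension tends to infinity. We apply this energy method to the drift $b=\chi\nabla\log v$ in Theorem \ref{thm_fb}(\textit{i}).

\begin{definition}
A vector field $b$ on $[0,T[\times\Omega$ is form-bounded with form-bound $\delta$, written $b\in\mathbf F_\delta$, if there is $0\le g\in L^1(0,T)$ such that for a.e.\,$t$
$$
\|b(t)\varphi\|_2^2\leq\delta\|\nabla\varphi\|_2^2+g(t)\|\varphi\|_2^2\quad\forall\,\varphi\in W^{1,2}(\Omega).
$$
\end{definition}

Here is a summary of the results.

\begin{theoremA}
{\rm(\textit{i})} For every $0<\chi<1$ and all sufficiently large $d$, system \eqref{ks} has a solution that blows up in finite time, in every smooth bounded domain $\Omega\subset\mathbb R^d$.

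\smallskip

{\rm(\textit{ii})} There is an absolute constant $K$ such that, for all $d\geq4K^2$ and all such $\Omega$,
$$
\sqrt{\frac2d}\leq\chi_*(\Omega)\leq\frac{K}{\sqrt d}.
$$

{\rm(\textit{iii})} As $d\to\infty$, the least form-bound of the drift that is compatible with blow up has order $d^{-2}$.
\end{theoremA}

The lower bound in (\textit{ii}) is Winkler's theorem. Theorems \ref{thm_main} and \ref{thm_fb} give the precise statements.

\subsection{About the proofs}

The $L^p$ energy inequality for $u$ closes when $p<2/\sqrt\delta$, and a bound in $L^p$ with $p>\frac d2$ prevents blow up. So a singularity needs $\sqrt\delta\geq4/d$. For a radial self-similar solution we write the drift in the units of Hardy's inequality,
$$
b=-\chi^2(d-2)\,a\,\frac{x}{|x|^2},\qquad\text{so that}\quad\sqrt\delta\leq2\chi^2\sup|a|.
$$
With this normalization the dimension enters the profile equations only through
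\begin{equation}
\label{eps}
\eps:=\frac{2}{\chi^2(d-2)},
\end{equation}
and the energy method excludes only profiles with $\sup|a|<\frac{d-2}{d}\eps$. We look for a profile with $a$ of order one as $\eps\downarrow0$.

At $\eps=0$ the profile equations become an autonomous system in $\mathbb R^3$, which remains regular at $\chi=0$. The main new observation is that this system has a travelling pulse (Theorem \ref{thm_pulse}). In the original variables the pulse is a thin spherical front that collapses to a point. Theorem \ref{thm_prof} joins it to a regular core and to a decaying tail. Theorem \ref{thm_loc} then restores the boundary and the term $-v$. The construction does not use the De Giorgi estimates of \cite{K}.

\subsection{More on the existing results}

(i) For the classical Keller--Segel system, where the drift is $\nabla v$, blow up in the fully parabolic case with $d\geq3$ was proved in \cite{W3} by means of a Lyapunov functional. No such functional is known for \eqref{ks}. The result of \cite{W2} gives arbitrarily large densities in a singular limit, but not a singularity of a fixed solution.

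\smallskip

(ii) Collapsing spherical fronts are known for the classical parabolic-elliptic system \cite{HMV,CGMN}. They carry a fixed mass to the origin. The front constructed here is self-similar and concentrates no mass.

\smallskip

(iii) It is a well established method to realize a self-similar singularity by adjusting finitely many unstable modes, see e.g.\,\cite{BK,CRS}. Theorem \ref{thm_loc} is a version of it for \eqref{ks}.

\subsection{Notations}

We write $\|\cdot\|_p$ for the norm of $L^p$, and $f\asymp g$ if $f/g$ is bounded above and below by positive constants. The constant $C$ may change from line to line.

\section{Blow up and critical strengths}

\begin{theorem}[Finite time blow up]
\label{thm_main}
For every $0<\chi_1<1$ there are constants $K$, $K'$, depending only on $\chi_1$, with the following property. Let
$$
\frac{K}{\sqrt d}\leq\chi\leq\chi_1,
$$
let $\Omega\subset\mathbb R^d$ be a smooth bounded domain, and let $x_0\in\Omega$. Then there exist $T>0$, $0<\beta<1$ and a positive solution $(u,v)\in C^\infty([0,T[\times\bar\Omega)$ of \eqref{ks} such that:

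\begin{enumerate}[label=(\roman*)]
\item $u(t,x)\asymp\big(T-t+|x-x_0|^2\big)^{-1-\beta}$ and $v(t,x)\asymp\big(T-t+|x-x_0|^2\big)^{-\beta}$.

\item $\chi\nabla\log v\in\mathbf F_\delta$ with $\delta=K'\chi^4$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Critical form-bound]
\label{thm_fb}
{\rm(\textit{i})} Let $(u,v)$ be a smooth positive solution of \eqref{ks} on $[0,T[$, $T<\infty$. If $\chi\nabla\log v\in\mathbf F_\delta$ with $\delta<16/d^2$, then $u$ is bounded on $[0,T[\times\Omega$.

\smallskip

{\rm(\textit{ii})} There is an absolute constant $K''$ such that, for all large $d$, assertion {\rm(\textit{i})} fails with $\delta=K''/d^2$.
\end{theorem}

Assertion (\textit{i}) is the $L^p$ argument of \cite{KS,K} followed by a standard bootstrap. The new part is (\textit{ii}).

\begin{remark}
The values of $\chi$ in Theorem \ref{thm_main} lie inside the range treated in \cite{LW}. Hence the global generalized solutions constructed there are not classical in general.
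\end{remark}

\begin{remark}
The constant $K$ comes from a compactness argument and is not explicit. We do not decide whether blow up occurs for $d=3$, and the construction does not apply to $\chi\geq1$.
\end{remark}

\section{Self-similar profiles and pulses}

\textbf{1.~}Drop the term $-v$ in \eqref{ks}. The functions
\begin{equation}
\label{ss}
u_*(t,x)=|t|^{-1-\beta}U\big(x/\sqrt{|t|}\big),\qquad v_*(t,x)=|t|^{-\beta}V\big(x/\sqrt{|t|}\big),\qquad t<0,
\end{equation}
solve the resulting system on $\mathbb R^d$ if and only if
\begin{equation}
\label{prof}
\left\{
\begin{array}{l}
\Delta U-\chi\,{\rm div}\,(U\nabla\log V)=\frac12y\cdot\nabla U+(1+\beta)U,\\[1mm]
\Delta V+U=\frac12y\cdot\nabla V+\beta V.
\end{array}
\right.
\end{equation}

\begin{theorem}[Profiles]
\label{thm_prof}
For every $0<\chi_1<1$ there are $\eps_0\in]0,1[$ and $C_0$ such that the following holds. If $0<\chi\leq\chi_1$ and the number \eqref{eps} satisfies $\eps\leq\eps_0$, then for some $0<\beta\leq\eps^2$ system \eqref{prof} has a smooth positive radial solution on $\mathbb R^d$ with
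\begin{equation}
\label{prof_grad}
|\nabla\log U|+|\nabla\log V|\leq C_0\frac{\chi(d-2)}{|y|},
\end{equation}
\begin{equation}
\label{prof_decay}
U\asymp(1+|y|)^{-2-2\beta},\qquad V\asymp(1+|y|)^{-2\beta}.
\end{equation}
\end{theorem}

\begin{theorem}[Localization]
\label{thm_loc}
Let $\beta>0$, and let $(U,V)$ be a smooth positive solution of \eqref{prof} satisfying \eqref{prof_grad}, \eqref{prof_decay}. Let $\Omega\ni0$ be a smooth bounded domain. Then there exist $T>0$, $0<\gamma<\frac12$ and a smooth positive solution of \eqref{ks} on $[-T,0[\times\bar\Omega$ such that
$$
u\asymp u_*,\qquad v\asymp v_*,\qquad|\nabla\log v|\leq|\nabla\log v_*|+C|t|^{-\gamma}.
$$
\end{theorem}

\textbf{2.~}Let us write the radial version of \eqref{prof} in dimension-free form. Put
$$
r=|y|,\qquad\tau:=\chi(d-2)\log r,\qquad\sigma:=\frac{r^2}{2(d-2)},\qquad c:=\frac{1-\sigma}{\chi},
$$
and let the prime denote $d/d\tau$. Then
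$$
\sigma=1-\chi c,\qquad\sigma'=\eps\chi\sigma,\qquad c'=-\eps\sigma.
$$
The new unknowns are
$$
a:=-(\log V)',\qquad q:=-\big(\log(UV^{-\chi})\big)',\qquad z:=\eps\sigma Z,\quad\text{where }Z:=U/V.
$$
Using $r^2\Delta=(r\partial_r)^2+(d-2)r\partial_r$, one finds that for $r>0$ system \eqref{prof} is equivalent to
\begin{equation}
\label{ode}
\tag{$\mathbb S_\eps$}
\left\{
\begin{array}{l}
a'=a^2-ca+z-\eps\beta\sigma,\\[1mm]
q'=q^2-cq+a(\sigma+\chi q)-\eps(1+\beta)\sigma,\\[1mm]
z'=z(\eps\chi+R),\qquad R:=(1-\chi)a-q.
\end{array}
\right.
\end{equation}
The last equation can also be written as $Z'=RZ$.

If $\eps=0$, then $c$ and $\sigma$ are constant. Replacing $(a,q,z)(\tau)$ by $(ca,cq,c^2z)(c\tau)$ and setting $s:=\frac1c-\chi$, we arrive at
\begin{equation}
\label{lim}
\tag{$\mathbb S_0$}
a'=a^2-a+z,\qquad q'=q^2-q+a(s+\chi q),\qquad z'=zR.
\end{equation}

\begin{theorem}[Pulse]
\label{thm_pulse}
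Let $0\leq\chi<1$. There exist $0<s_I<s_J<1-\chi$ and $0<\eta_0\leq\frac1{32}\wedge\frac{1-\chi-s_J}{4}$ such that the following are true.

\begin{enumerate}[label=(\roman*)]
\item For each $s\in[s_I,s_J]$, system \eqref{lim} has exactly one solution $\mathsf x_s=(a,q,z)$ that stays in $[0,2\eta_0]^3$ for $\tau\leq0$ and has $z(0)=\eta_0$. It depends continuously on $s$. We extend it to its maximal interval of existence.

\item For some $s\in]s_I,s_J[$ one has $\mathsf x_s(\tau)\to(0,1,0)$ as $\tau\to+\infty$.

\item For every $\eta>0$ there are $s_-<s_+$ in $[s_I,s_J]$ and a continuous function $\tau_*:[s_-,s_+]\to[0,\infty[$ such that the point $(a,q,z)=\mathsf x_s(\tau_*(s))$ satisfies
$$
0<a<\eta,\qquad0<z<\eta,\qquad\tfrac14\leq q\leq3,
$$
with $q=3$ if $s=s_-$ and $q=\frac14$ if $s=s_+$.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{thm_pulse}}

Let $0<s<1-\chi$ and $\mu:=1-\chi-s$. Solutions of \eqref{lim} satisfy
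\begin{equation}
\label{der}
\begin{gathered}
a''=(2a-1)a'+zR,\qquad q''=(2q-1+\chi a)q'+(s+\chi q)a',\\
R'=(1-\chi)a'-q',
\end{gathered}
\end{equation}
and
\begin{equation}
\label{R_id}
R=q'+\mu a-q(q+\chi a),\qquad R'=R(a+q-1)+(1-\chi)z-sa.
\end{equation}
The open positive octant is forward invariant. It contains exactly one equilibrium,
$$
E_s=(a_*,\mu,z_*),\qquad a_*=\frac{\mu}{1-\chi}\in]0,1[,\quad z_*=a_*(1-a_*).
$$

\begin{lemma}
\label{lem_left}
There is an absolute constant $0<\eta_*\leq\frac1{32}$ such that assertion {\rm(\textit{i})} of Theorem \ref{thm_pulse} holds for all $s$ with $0<\eta_0\leq\eta_*\wedge\frac\mu4$. On $]-\infty,0]$ the functions $a,q,z,a',q',R$ are positive.
\end{lemma}

\begin{proof}
Start a solution at $(0,0,z_0)$ with $0<z_0<\eta_0$, and follow it while $z\leq\eta_0$. Then $a<2\eta_0$, because $a'<0$ at $a=2\eta_0$. Immediately after the start, $a'$, $q'$ and $R$ are positive. While $R>0$, equations \eqref{der} keep $a'$ and $q'$ positive, and $q+\chi a\leq a$. So \eqref{R_id} gives
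$$
R\geq a(\mu-a)\geq\mu a/2.
$$
Thus $R$ stays positive and $z$ reaches $\eta_0$. Shift this moment to $\tau=0$. Since $R\leq2\eta_0$, the starting time tends to $-\infty$ as $z_0\downarrow0$.

A subsequential limit is a solution on $]-\infty,0]$ with values in $[0,2\eta_0]^3$. It satisfies $z(0)=\eta_0$, $a',q'\geq0$ and $R\geq\mu a/2$. Clearly $z>0$. The equations now show, in turn, that none of the non-negative functions $a$, $q$, $R$, $a'$, $q'$ can vanish.

For uniqueness, let $(\bar a,\bar q,\bar z)$ be the difference of two such solutions, and put $\|f\|:=\sup_{\tau\leq0}e^{\tau/2}|f(\tau)|$. Integrate the first two equations from $-\infty$ against the kernel $e^{-(\tau-\tau')}$, and the third one from $0$. This gives, with an absolute constant $C$,
$$
\|\bar a\|\leq2\|\bar z\|+C\eta_0\|\bar a\|,\quad\|\bar q\|\leq C\|\bar a\|+C\eta_0\|\bar q\|,\quad\|\bar z\|\leq C\eta_0(\|\bar a\|+\|\bar q\|+\|\bar z\|).
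$$
Hence the difference vanishes if $\eta_*$ is small. Continuity in $s$ follows from uniqueness and the Arzel\`a--Ascoli theorem.
\end{proof}

Define two sets of parameters:
\begin{align*}
I&:=\{s\mid\text{for some }\tau,\ q'>0\text{ on }]-\infty,\tau]\text{ and }a(\tau)\vee q(\tau)>1\},\\
J&:=\{s\mid q'<0\text{ somewhere, or }\mathsf x_s(\tau)\to E_s\text{ as }\tau\to+\infty\}.
\end{align*}
Once $q>1$, we have $q'>0$ from then on. Once $a>1$, we have $a'>0$ from then on, so a positive $q'$ stays positive by \eqref{der}. Hence, for $s\in I$, we have $q'>0$ throughout and $a\vee q>1$ from some moment on. In particular, $I\cap J=\varnothing$.

\begin{lemma}
\label{lem_tri}
{\rm(\textit{i})} We have $q'>0$ up to and including the first zero of $a'$, and everywhere if there is no such zero. After that zero, $a'$, $R$ and $R'$ are negative for as long as $q'\geq0$. The function $q'$ changes sign at its first zero.

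\smallskip

{\rm(\textit{ii})} If $s\notin I\cup J$, then $\mathsf x_s$ is global, $q'>0$ everywhere, $a'<0$ for large $\tau$, and $\mathsf x_s\to(0,1,0)$.
\end{lemma}

\begin{proof}
(\textit{i}) The first claim follows from the equation for $q''$. At the first zero of $a'$ we have $zR=a''\leq0$ and $R'=-q'<0$. So $R$, and therefore $a'$, is negative immediately afterwards. By \eqref{der}, these signs persist while $q'\geq0$. At the first zero of $q'$ we then have $q''=(s+\chi q)a'<0$.

(\textit{ii}) By (\textit{i}), $q'>0$ throughout. Hence $a,q\leq1$ and the solution is global.

Suppose that $a'>0$ everywhere. Then $a$, $q$, $R$ have limits $a_\infty>0$, $q_\infty>0$, $R_\infty$, and
$$
\int_\tau^{\tau+1}z\to a_\infty(1-a_\infty).
$$
This excludes $R_\infty>0$. If $R_\infty<0$, then $z\to0$ and $a_\infty=1$, so \eqref{R_id} gives $R'\to R_\infty q_\infty-s<0$, which is impossible. If $R_\infty=0$, then $z$ converges as well. The first identity in \eqref{R_id} gives $a_\infty=a_*$, so $\mathsf x_s\to E_s$, contrary to $s\notin J$.

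Thus $a'$ has a zero. By (\textit{i}), $z\to0$ and $a$ decreases to a root of $a^2-a$ that is smaller than $1$, i.e.\,to $0$. Then $q$ increases to $1$.
\end{proof}

\begin{lemma}
\label{lem_open}
The sets $I$ and $J$ are open.
\end{lemma}

\begin{proof}
By Lemma \ref{lem_left}, only one case needs an argument: $\mathsf x_s\to E_s$ with $q'>0$ everywhere. In this case $R\to0$, so $a'>0$ everywhere by Lemma \ref{lem_tri}(\textit{i}). It suffices to show that $E_s$ is a hyperbolic sink.

In the coordinates $(a,q,\log z)$, the linearization at $E_s$ is
$$
M=\begin{pmatrix}-\alpha_1&0&z_*\\ \alpha_3&-\alpha_2&0\\1-\chi&-1&0\end{pmatrix},\qquad
\begin{array}{l}
\alpha_1=1-2a_*,\\ \alpha_2=1-(2-\chi)a_*,\\ \alpha_3=s+\chi\mu>0.
\end{array}
$$
Its characteristic polynomial is
$$
P(\ell)=\ell(\ell+\alpha_1)(\ell+\alpha_2)+z_*\big(\alpha_3-(1-\chi)(\ell+\alpha_2)\big).
$$
Since $P(0)=\mu z_*>0$ and $P(-\alpha_2)=\alpha_3z_*>0$, there is a real root $\ell_1<0\wedge(-\alpha_2)$. Its eigenvector $e$ satisfies $(\ell_1+\alpha_2)e_2=\alpha_3e_1$, so $e_1e_2<0$. The product of the other two roots is positive. Hence, if $E_s$ is not a hyperbolic sink, both of them are non-zero and have non-negative real part. Assume this.

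By \eqref{der}, the vector $\xi=(a',q',R)$ solves a linear system whose matrix tends to $M$, and $\xi\to0$. Choose $\tau_j\to\infty$ with $|\xi(\tau_j)|=\max_{\tau\geq\tau_j}|\xi(\tau)|$. A subsequence of $\xi(\tau_j+\cdot)/|\xi(\tau_j)|$ converges to a non-zero solution of $\bar\xi'=M\bar\xi$ on $\mathbb R$. This solution is bounded for $\tau\geq0$ and has $\bar\xi_1,\bar\xi_2\geq0$ on $\mathbb R$.

By boundedness, $\bar\xi$ is the sum of a multiple of $e^{\ell_1\tau}e$ and a periodic function with mean zero. Letting $\tau\to-\infty$ and using $e_1e_2<0$, we see that the first summand vanishes. Then $\bar\xi_1=\bar\xi_2=0$, and the first equation gives $\bar\xi_3=0$. This is a contradiction.
\end{proof}

\begin{lemma}
\label{lem_ends}
If $4s<(1-\chi)^2$, then $s\in I$. If $\mu$ is smaller than a positive constant depending only on $\chi$, then $s\in J$.
\end{lemma}

\begin{proof}
1.~Let $4s<(1-\chi)^2$. Follow $\mathsf x_s$ from $\tau=0$ while $a\leq1$ and $R>0$. Then $a',q'>0$, and so
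$$
q^2-(1-\chi)q+sa>0.
$$
Therefore $q$ cannot take the value $\frac{1-\chi}2$. Since $q(0)\leq\frac{1-\chi}{16}$, it stays below this value. The last inequality now gives $q<\frac{2s}{1-\chi}a<\frac{1-\chi}2a$, so $R>\frac{1-\chi}2a$. Thus $R$ does not vanish and $z$ grows at least exponentially. Hence $a$ reaches $1$, and at that moment $a'=z>0$. So $s\in I$.

\smallskip

2.~Let $\mu<\frac12$, and suppose that $z$ reaches $\frac1{16}$, for the first time at $\tau_1$. Up to $\tau_1$ we have $a\leq\frac18$ and $q\leq\frac14$, since the corresponding derivatives are negative at these values. By \eqref{R_id}, the function $W:=\log z-q$ satisfies
\begin{equation}
\label{W}
W'\leq\frac\mu8-q^2.
\end{equation}
It follows that $z\geq\frac1{16}e^{-3/8}>\frac1{32}$ on $[\tau_1-\mu^{-1},\tau_1]$. Since $a'\geq-a+z$ and $q'\geq-q+sa$, we obtain $q\geq c_0s$ on $[\tau_1-\mu^{-1}+2,\tau_1]$, with an absolute constant $c_0>0$. Integrating \eqref{W}, we get
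$$
-\tfrac14\leq W(\tau_1)-W(\tau_1-\mu^{-1})\leq\tfrac18-(\mu^{-1}-2)c_0^2s^2.
$$
This is false for small $\mu$. So $z<\frac1{16}$, $a\leq\frac18$ and $q\leq\frac14$ for all $\tau$. Hence $s\notin I$, and Lemma \ref{lem_tri}(\textit{ii}) forces $s\in J$.
\end{proof}

\subsubsection*{Proof of Theorem \ref{thm_pulse}, completed}
Choose $s_I<s_J$ as in the two parts of Lemma \ref{lem_ends}. Then fix $\eta_0$ so that Lemma \ref{lem_left} applies on $[s_I,s_J]$. This gives (\textit{i}). Within this interval put
$$
s'':=\inf J,\qquad s':=\sup\big(I\cap[s_I,s'']\big).
$$
Since $I$ and $J$ are open and disjoint, $[s',s'']$ meets neither of them. Lemma \ref{lem_tri}(\textit{ii}) gives (\textit{ii}).

To prove (\textit{iii}), we may assume $\eta<\frac18$. Consider the conditions
\begin{equation}
\label{box}
q'>0\text{ on }]-\infty,\tau_0],\quad a'(\tau_0)<0,\quad a(\tau_0),z(\tau_0)<\eta,\quad\tfrac12<q(\tau_0)<1.
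\end{equation}
They are open in $s$. For $s\in[s',s'']$ they hold at some $\tau_0\geq0$, and then at all later times. By compactness, one $\tau_0$ serves for all $s$ in a neighbourhood of $[s',s'']$. Choose $[s_-,s_+]$ inside this neighbourhood with $s_-\in I$ and $s_+\in J$.

Let $\tau_1(s)\in]\tau_0,\infty]$ be the first time after $\tau_0$ at which $q\in\{\frac14,3\}$. Until then $R\leq a-q<-\frac18$, so $a'$ stays negative and $a,z<\eta$. If $\tau_1=\infty$, then $z\to0$ and $a\to0$. We have $q'<0$ at $q=\frac14$ and $q'>0$ at $q=3$. Hence $\tau_1$ is continuous as a map into $]\tau_0,\infty]$.

For $s_-\in I$, the function $q$ increases and eventually exceeds $1$. So it reaches $3$.

For $s_+\in J$, the derivative $q'$ becomes negative before $\tau_1$. Otherwise $q$ would reach $3$, giving $s_+\in I$, or the solution would tend to $(0,1,0)$ with $q'>0$, giving $s_+\notin J$. Since $a'<0$, the derivative $q'$ then stays negative, and $q<1$. As $q^2-q$ has no root in $[\frac14,1[$, the function $q$ reaches $\frac14$.

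Thus $\tau_1(s_\pm)<\infty$, and we take $\tau_*(s):=\tau_1(s)\wedge\big(\tau_1(s_-)\vee\tau_1(s_+)\big)$. \hfill\qed

\section{Proof of Theorem \ref{thm_prof}}

By compactness of $[0,\chi_1]$, it suffices to treat all $\chi>0$ in a small neighbourhood of a given $\chi_0\in[0,1[$. Take $s_I$, $s_J$, $\eta_0$, $\mathsf x_s$ from Theorem \ref{thm_pulse} applied with $\chi_0$, and put
$$
\underline c:=\frac{2}{1+\chi_0+s_J},\qquad\bar c:=\frac1{\chi_0+s_I}.
$$
Then $1<\underline c<\frac1{\chi_0+s_J}$, and
\begin{equation}
\label{c_low}
2\eta_0c\leq c-1\quad\text{for }c\geq\underline c.
\end{equation}
For $\chi$ close to $\chi_0$ we have $1-\chi\bar c\geq\sigma_0$ with a fixed $\sigma_0>0$. We always assume $\eps\leq\frac14$.

\subsection{The core}

For $\theta\geq0$ and $0\leq\beta\leq1$, consider the regular radial solution of \eqref{prof} with $V(0)=1$, $U=\theta\tilde U$, $\tilde U(0)=1$. Near $r=0$ it is obtained by a contraction in $C^1$ from
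\begin{align*}
r^{d-1}V_r&=\int_0^r\rho^{d-1}\big(\beta V+\tfrac\rho2V_r-\theta\tilde U\big)d\rho,\\
r^{d-1}\Big(\tilde U_r-\chi\frac{\tilde UV_r}{V}\Big)&=\int_0^r\rho^{d-1}\big((1+\beta)\tilde U+\tfrac\rho2\tilde U_r\big)d\rho.
\end{align*}
It is smooth near $0\in\mathbb R^d$ and depends continuously on $(\theta,\beta)$. Defining $q$ by means of $\tilde U$, we obtain a solution of \eqref{ode} with $a,q,z=O(\sigma)$ and $Z\to\theta$ as $\tau\to-\infty$.

Let $\hat\tau$ be the first time at which $z=\eta_0c^2$ or $c=\underline c$. Put $\hat c(\theta,\beta):=c(\hat\tau)$.

\begin{proposition}
\label{prop_core}
The solution exists up to $\hat\tau$, and on $]-\infty,\hat\tau]$
\begin{equation}
\label{core}
R>0,\qquad-\eps\leq a\leq2\eta_0\hat c,\qquad-4\eps\leq q\leq2\eta_0\hat c,\qquad0\leq z\leq\eta_0\hat c^2.
\end{equation}
The function $\hat c$ is continuous, $\hat c(0,\beta)=\underline c$, and $\hat c(\Theta,\beta)>\bar c$ for $\Theta:=\bar c^2/(\eps\sigma_0)$.
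\end{proposition}

\begin{proof}
Before $\hat\tau$ we have $c>1$ and $0<\sigma<1$. At $a=-\eps$ we have $a'>0$. At $a=2\eta_0c$ we have
$$
(a-2\eta_0c)'\leq\eta_0\big(2\eps-(1-4\eta_0)c^2\big)<0.
$$
Hence $-\eps\leq a\leq2\eta_0c$. At $q=-4\eps$ we then have $q'\geq4\eps c-8\eps\eta_0c-3\eps>0$. So $q\geq-4\eps$.

Next, \eqref{ode} yields
\begin{equation}
\label{R_eq}
R'=R(a+q-c)+(1-\chi)z-\sigma a+\eps\sigma(1+\chi\beta).
\end{equation}
Near $-\infty$ this gives $R'+cR\geq\eps\sigma-O(\sigma^2)>0$, so $R>0$ there.

We claim that, as long as $R>0$, we have $a'>0$ wherever $a>0$. Write $a'=(a-c)a+S$, where $S=\eps\sigma(Z-\beta)$. Since $Z$ is non-decreasing, once $S$ is positive it stays positive and $S'>0$. Before that, $a\leq0$. So on a maximal interval where $a>0$,
$$
a''=(2a-c)a'+\eps\sigma a+S'>(2a-c)a'.
$$
Since $a$ tends to $0$ at the left end of this interval, $a'$ is positive at points arbitrarily close to that end. The claim follows.

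Suppose that $R$ has a first zero. If $a\leq0$ there, then $R'>0$ by \eqref{R_eq}. If $a>0$ there, then $a'\geq0$. Also $q=(1-\chi)a$, so \eqref{c_low} gives
$$
q'=a\big((1-\chi)a-(c-1)\big)-\eps(1+\beta)\sigma<0.
$$
Again $R'=(1-\chi)a'-q'>0$. Both cases are impossible at a first zero. Hence $R>0$, that is, $q<(1-\chi)a$, and the solution exists up to $\hat\tau$. Since $z$ and $a\vee0$ are non-decreasing, \eqref{core} follows.

We have $c'<0$, and $(z/c^2)'>0$ wherever $z>0$. Therefore $\hat c$ is continuous. The last two assertions follow from $z\equiv0$ for $\theta=0$ and from $z\geq\eps\sigma\theta$.
\end{proof}

\subsection{The tail}

In this subsection we shift $\tau$ so that the tail starts at $\tau=0$. We are given
\begin{equation}
\label{data}
c(0)=c^0\in[\underline c,\bar c],\qquad a^0,z^0\in[0,\kappa^2],\qquad\beta\in[0,\eps^2],
\end{equation}
where $\kappa>0$ will be small. The constants $C$ below depend only on $\bar c$ and $\sigma_0$.

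Let $\lambda=\lambda(\tau)$ be the positive root of
$$
\lambda^2-c\lambda=\eps\sigma.
$$
Then $\lambda>c\vee\eps\chi$, and
\begin{equation}
\label{lambda}
-\lambda'=\eps\sigma\frac{\lambda-\eps\chi}{2\lambda-c}\in]0,\eps\sigma[.
\end{equation}
Define
$$
\mathcal G:=\{g\in C([0,\infty[)\mid|g(\tau)|\leq\kappa e^{-\tau/8}+\eps^2\},
$$
with the topology of locally uniform convergence. For $g\in\mathcal G$ put $\alpha:=\lambda g$, and consider the decoupled system
\begin{equation}
\label{tail}
\left\{
\begin{array}{ll}
q'=q^2-cq+\alpha(\sigma+\chi q)-\eps(1+\beta)\sigma,&\\[1mm]
z'=z\big(\eps\chi+(1-\chi)\alpha-q\big),&z(0)=z^0,\\[1mm]
\tilde a'=\alpha^2-c\tilde a+z-\eps\tilde\beta\sigma,&\tilde a(0)=a^0.
\end{array}
\right.
\end{equation}

\begin{proposition}
\label{prop_tail}
There is $\kappa=\kappa(\bar c,\sigma_0)\in]0,1[$ such that the following holds for all sufficiently small $\eps$. There is exactly one number $\tilde\beta$ and one solution of \eqref{tail} on $[0,\infty[$ with $q$ and $\tilde a$ bounded. They satisfy
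$$
\frac\lambda3\leq q\leq2\lambda,\qquad(1-\chi)\alpha-q\leq-\frac\lambda4,\qquad0\leq\tilde\beta\leq\eps^2,\qquad\tilde g:=\frac{\tilde a}{\lambda}\in\mathcal G,
$$
and $\tilde\beta>0$ if $a^0>0$. The map $(c^0,a^0,z^0,\beta,g)\mapsto(q(0),\tilde\beta,\tilde g)$ is continuous and has relatively compact range.
\end{proposition}

\begin{proof}
Assume $\kappa+\eps^2\leq\frac1{20}$. Define $\tau_1<\tau_2$ by $c(\tau_1)=\frac12$ and $c(\tau_2)=0$. Then $\tau_1\geq\frac1{2\eps}$, so $e^{-\tau_1/8}\leq\eps^4$ for small $\eps$. We have
\begin{align*}
\tfrac12\leq\lambda\leq C,\quad\sigma\leq1\qquad&\text{on }[0,\tau_1],\\
\lambda\leq1,\quad\sigma\geq\tfrac12,\quad|g|\leq2\eps^2\qquad&\text{on }[\tau_1,\infty[.
\end{align*}

Step 1.~Let $F(q)$ be the right-hand side of the first equation in \eqref{tail}. On both of the above intervals,
$$
|\alpha|(\sigma+2\lambda)\leq\tfrac29\lambda^2+\tfrac14\eps\sigma.
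$$
Using $c\lambda=\lambda^2-\eps\sigma$ and \eqref{lambda}, we obtain
$$
F(\lambda/3)\leq-\tfrac5{12}\eps\sigma<\lambda'/3,\qquad F(2\lambda)>0>2\lambda'.
$$
So the strip $\frac\lambda3\leq q\leq2\lambda$ is invariant backward in $\tau$. Solving backward from times that tend to infinity, we obtain a solution on $[0,\infty[$ that lies in the strip.

The difference $\bar q$ of two bounded solutions satisfies $\bar q'=(-c+O(1))\bar q$. Since $c\to-\infty$, it vanishes. Continuous dependence follows from uniqueness.

\medskip

Step 2.~We have $(1-\chi)\alpha-q\leq\frac\lambda{20}-\frac\lambda3\leq-\frac\lambda4$. Hence $z\leq C\kappa^2\sigma e^{-(\tau\wedge\tau_1)/8}$. So $f:=\alpha^2+z\geq0$ satisfies
$$
f\leq C\kappa^2e^{-\tau/8}+C\eps^4\ \text{ on }[0,\tau_1],\qquad f\leq C\eps^4\sigma\ \text{ on }[\tau_1,\infty[.
$$

Step 3.~Put $\Gamma(\tau):=\exp\int_0^\tau c$, so that $(\Gamma\tilde a)'=\Gamma(f-\eps\tilde\beta\sigma)$. The function $\Gamma$ decays faster than any exponential. Therefore $\tilde a$ can be bounded only if
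$$
\tilde\beta=\frac{a^0+\int_0^\infty\Gamma f}{\int_0^\infty\eps\sigma\Gamma}\geq0.
$$
Make this choice. Then
\begin{equation}
\label{back}
\Gamma(\tau)\tilde a(\tau)=\int_\tau^\infty\Gamma(\eps\tilde\beta\sigma-f).
\end{equation}
On $[0,\tau_1]$ we have $c\geq\frac12$, so forward integration gives
\begin{equation}
\label{near}
-2\eps\tilde\beta\leq\tilde a\leq C\kappa^2e^{-\tau/8}+C\eps^4.
\end{equation}
In particular, $\tilde a(\tau_1)\leq C\eps^4$. On $[\tau_1,\tau_2]$ the function $\Gamma$ increases, and $\int_{\tau_1}^{\tau_2}\eps\sigma=\frac12$. Hence $\int_{\tau_1}^\infty\eps\sigma\Gamma\geq\frac12\Gamma(\tau_1)$, and \eqref{back} at $\tau_1$ yields
$$
\tilde\beta\leq C\eps^3,\qquad|f-\eps\tilde\beta\sigma|\leq C\eps^3\cdot\eps\sigma\ \text{ on }[\tau_1,\infty[.
$$
On $[\tau_1,\tau_2]$ we have $\lambda\geq\sqrt\eps$, and forward integration gives $|\tilde a|\leq C\eps^3\leq C\eps^{5/2}\lambda$.

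On $[\tau_2,\infty[$ we have $\lambda(\lambda+|c|)=\eps\sigma$, so $\lambda+|c|\geq\sqrt\eps\geq2\eps\chi$. By \eqref{lambda},
$$
-\frac{(\lambda\Gamma)'}{\Gamma}=|c|\lambda-\lambda'\geq\eps\sigma\frac{|c|+\lambda-\eps\chi}{2\lambda+|c|}\geq\frac{\eps\sigma}4.
$$
Thus $\int_\tau^\infty\eps\sigma\Gamma\leq4\lambda\Gamma$, and \eqref{back} gives $|\tilde a|\leq C\eps^3\lambda$.

Combining these bounds with \eqref{near}, we get
$$
|\tilde g|\leq C\kappa^2e^{-\tau/8}+C\eps^{5/2}\quad\text{on }[0,\infty[.
$$
So $\tilde g\in\mathcal G$ and $\tilde\beta\leq\eps^2$ if $\kappa$ and $\eps$ are small. The number $\tilde\beta$ and the function $\tilde g$ depend continuously on the data, by dominated convergence. By the equation, the functions $\tilde g$ are uniformly Lipschitz on bounded intervals, which gives compactness.
\end{proof}

\subsection{Matching}

Fix $\kappa$ from Proposition \ref{prop_tail}. Apply Theorem \ref{thm_pulse}(\textit{iii}) with $\eta=\kappa^2/(2\bar c^2)$, and put $c_\pm:=(\chi_0+s_\mp)^{-1}$. Then $\underline c<c_-<c_+\leq\bar c$. Let
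$$
\mathcal P:=[0,\Theta]\times[0,\eps^2],\qquad\Sigma:=\{(\theta,\beta)\in\mathcal P\mid c_-\leq\hat c(\theta,\beta)\leq c_+\}.
$$

Step 1.~For $(\theta,\beta)\in\Sigma$ put $s:=\hat c^{-1}-\chi_0\in[s_-,s_+]$, and rescale the core solution as
\begin{equation}
\label{resc}
\big(a/\hat c,\;q/\hat c,\;z/\hat c^2\big)(\hat\tau+\tau/\hat c).
\end{equation}
We claim that, as $(\eps,\chi)\to(0,\chi_0)$, this function is defined on $[0,\tau_*(s)]$ and its distance there from $\mathsf x_s$ tends to zero, uniformly over $\Sigma$.

Indeed, take a sequence of parameters along which $\hat c$ converges. Then $c(\hat\tau+\tau/\hat c)-\hat c\to0$ locally uniformly. By \eqref{core}, a subsequence of \eqref{resc} converges locally uniformly on $]-\infty,0]$ to a solution of \eqref{lim} with values in $[0,2\eta_0]^3$ and with $z(0)=\eta_0$. Theorem \ref{thm_pulse}(\textit{i}) identifies this limit. The claim now follows from continuous dependence on bounded intervals.

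Let $D(\theta,\beta)=(c^0,a^0,q^0,z^0)$ be the value of $(c,a,q,z)$ at the time $\hat\tau+\tau_*(s)/\hat c$. Take $(\eps,\chi)$ close enough to $(0,\chi_0)$. Then $a^0>0$, and $D$ is a continuous map of $\Sigma$ into the compact convex set
$$
\mathcal D:=[\underline c,\bar c]\times[0,\kappa^2]\times[0,4\bar c]\times[0,\kappa^2].
$$
Moreover, it maps $\{\hat c=c_\pm\}$ into the compact convex subsets
$$
\mathcal D_+:=\mathcal D\cap\{q^0\geq\tfrac52c^0\},\qquad\mathcal D_-:=\mathcal D\cap\{q^0\leq\tfrac3{10}c^0\}.
$$
Using Tietze's theorem, extend $D$ continuously to $\mathcal P$, with values in $\mathcal D_+$ on $\{\hat c\geq c_+\}$ and in $\mathcal D_-$ on $\{\hat c\leq c_-\}$.

\medskip

Step 2.~Given $(\theta,\beta,g)\in\mathcal P\times\mathcal G$, apply Proposition \ref{prop_tail} with $c^0,a^0,z^0$ taken from $D(\theta,\beta)$. Let $m:=q(0)-q^0$ be the mismatch between the tail and the core. Since $c^0<\lambda(0)<c^0+\eps$, we have
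\begin{equation}
\label{sign}
m>0\ \text{ if }\hat c\leq c_-,\qquad m<0\ \text{ if }\hat c\geq c_+.
\end{equation}
The map
$$
(\theta,\beta,g)\mapsto\big(0\vee(\theta+m)\wedge\Theta,\;\tilde\beta,\;\tilde g\big)
$$
sends the closed convex set $\mathcal P\times\mathcal G$ continuously into a compact subset of itself. By the Schauder--Tychonoff theorem it has a fixed point.

By \eqref{sign} and Proposition \ref{prop_core}, the fixed point has $0<\theta<\Theta$. Hence $m=0$, and \eqref{sign} shows that $(\theta,\beta)\in\Sigma$. Also $\tilde a=\alpha$ and $\tilde\beta=\beta>0$. So the core and the tail together form a solution of \eqref{ode} on $\mathbb R$. This is a smooth positive radial solution of \eqref{prof} on $\mathbb R^d$.

By \eqref{core}, Step 1 and Proposition \ref{prop_tail}, $|a|+|q|$ is bounded independently of $\eps$ and $\chi$. This gives \eqref{prof_grad}.

\medskip

Step 3.~It remains to prove \eqref{prof_decay}. Now $\eps$ and $\chi$ are fixed. In the tail, $Z'/Z\leq-\lambda/4\leq-\eps\chi/4$, so $Z=O(\sigma^{-1/4})$. Since $a$ and $q$ are bounded and $-c=(\sigma-1)/\chi$, system \eqref{ode} gives
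$$
a'=\frac\sigma\chi\big(a-\eps\chi\beta+O(\sigma^{-1/4})\big),\qquad q'=\frac\sigma\chi\big(q+\chi a-\eps\chi(1+\beta)+O(\sigma^{-1})\big).
$$
If $w$ is a bounded solution of $w'=\frac\sigma\chi(w-e)$, then $w(\tau)$ is a weighted average of $e$ over $[\tau,\infty[$. Consequently,
$$
-(\log V)'=\eps\chi\beta+O(\sigma^{-1/4}),\qquad-(\log U)'=\eps\chi(1+\beta)+O(\sigma^{-1/4}).
$$
The errors are integrable in $\tau$, and $\eps\chi\,d\tau=2\,dr/r$. So $r^{2\beta}V$ and $r^{2+2\beta}U$ have finite positive limits as $r\to\infty$. \hfill\qed

\section{Proof of Theorem \ref{thm_loc}}

In terms of $w=(\psi,\phi)=(\log u,\log v)$, system \eqref{ks} is semilinear:
\begin{equation}
\label{log}
\partial_tw-A\Delta w=\mathcal N(w)-(0,1),\qquad\partial_\nu w=0,
\end{equation}
where
$$
A=\begin{pmatrix}1&-\chi\\0&1\end{pmatrix},\qquad\mathcal N(w)=\big(|\nabla\psi|^2-\chi\nabla\psi\cdot\nabla\phi,\;|\nabla\phi|^2+e^{\psi-\phi}\big).
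$$
The semigroup $e^{tA\Delta}$ has diagonal entries $e^{t\Delta}$ and off-diagonal entry $-\chi t\Delta e^{t\Delta}$. On $\mathbb R^d$ it is the convolution with $t^{-d/2}G(\cdot/\sqrt t)$, where $G$ is a matrix of Schwartz functions with integral equal to the identity. Both on $\mathbb R^d$ and on $\Omega$ with the Neumann condition, the standard estimates for the heat semigroup \cite{Lu} give
\begin{equation}
\label{heat}
\|e^{tA\Delta}f\|_\infty+\sqrt t\,\|\nabla e^{tA\Delta}f\|_\infty\leq C\|f\|_\infty,\qquad0<t\leq1.
\end{equation}

Put $w_*:=(\log u_*,\log v_*)$ and $\varrho:=|x|+\sqrt{|t|}$. Then $\partial_tw_*-A\Delta w_*=\mathcal N(w_*)$, and
$$
|\nabla w_*|\leq C\varrho^{-1},\qquad u_*/v_*\leq C\varrho^{-2}.
$$
So the linearization $\mathcal L$ of $\mathcal N$ at $w_*$ satisfies
\begin{equation}
\label{L}
|\mathcal Lh|\leq C\big(\varrho^{-1}|\nabla h|+\varrho^{-2}|h|\big).
\end{equation}
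For a measurable function $f$ of $t<0$ and $x$, we write $[f]:=\sup_t|t|^{\frac12+\gamma}\|f(t)\|_\infty$.

\begin{proposition}
\label{prop_lin}
There exist $0<\gamma<\frac12$ and a linear operator $\mathcal R$ such that, whenever $[f]<\infty$, the function $h=\mathcal Rf$ is a mild solution of
\begin{equation}
\label{lin}
\partial_th-A\Delta h-\mathcal Lh=f\quad\text{on }]-\infty,0[\times\mathbb R^d
\end{equation}
and satisfies, for $-1\leq t<0$,
$$
|\nabla h|+\varrho^{-1}|h|\leq C|t|^{-\gamma}[f],\qquad|h|\leq C(1+|x|)[f].
$$
\end{proposition}

\begin{proof}
Let $X$ be the Banach space of $h\in C^1(\mathbb R^d,\mathbb R^2)$ with finite norm $|h(0)|+\|\nabla h\|_\infty$. By \eqref{heat}, \eqref{L} and Picard iteration, the Cauchy problem for \eqref{lin} on $[-1,-\frac14]$ has a unique mild solution that is bounded in $X$. For $f=0$, define the operator
$$
S:h(-1)\mapsto2h(-\tfrac14,\cdot/2).
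$$
Duhamel's formula gives $S=S_0+S_1$, where $S_0h=2(e^{\frac34A\Delta}h)(\cdot/2)$.

For $h(-1)$ in the unit ball of $X$ we have $|\mathcal Lh|\leq C(1+|x|)^{-1}$ on $[-1,-\frac14]$. Hence the gradient of the Duhamel integral is bounded by $C(1+|x|)^{-1}$ and is bounded in $C^{1/2}$. So $S_1$ is compact. Next,
$$
S_0^jh=2^j\big(e^{(1-4^{-j})A\Delta}h\big)(2^{-j}\cdot),\qquad\|\nabla S_0^jh\|_\infty\leq\|G\|_1\|\nabla h\|_\infty.
$$
Thus $S_0^j$ differs from an operator of norm at most $\|G\|_1$ by an operator of finite rank. It follows that the essential spectral radius of $S$ is at most $1$. So its spectrum outside the closed unit disc is discrete, and we can choose $0<\gamma<\frac12$ such that the circle of radius $4^\gamma$ does not meet the spectrum. Let $\Pi$ be the spectral projection for the part of the spectrum outside this circle. It maps real functions to real functions.

Put $h_j:=2^jh(-4^{-j},2^{-j}\cdot)$, $j\in\mathbb Z$. By the scaling invariance of $\mathcal L$, equation \eqref{lin} is equivalent to
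$$
h_{j+1}=Sh_j+f_j,
$$
where $f_j\in X$ depends linearly on $f$ and $\|f_j\|_X\leq C4^{j\gamma}[f]$. We choose the solution
$$
h_j=\sum_{i<j}S^{j-1-i}(1-\Pi)f_i-\sum_{i\geq j}S^{j-1-i}\Pi f_i.
$$
Both series converge geometrically, and $\|h_j\|_X\leq C4^{j\gamma}[f]$. Scaling back, we obtain
$$
\|\nabla h(t)\|_\infty+|t|^{-\frac12}|h(t,0)|\leq C|t|^{-\gamma}[f],
$$
which gives the first estimate. By \eqref{L}, $\|\mathcal Lh(t)+f(t)\|_\infty\leq C|t|^{-\frac12-\gamma}[f]$. This is integrable on $]-1,0[$, so Duhamel's formula started at $t=-1$ gives the second estimate.
\end{proof}

\subsubsection*{Proof of Theorem \ref{thm_loc}, completed}
Fix cut-off functions $\zeta_0,\dots,\zeta_3\in C_c^\infty(\Omega)$ with values in $[0,1]$, such that $\zeta_0=1$ near $0$ and $\zeta_{i+1}=1$ near the support of $\zeta_i$. We work on $]-T,0[\times\Omega$ with $T\leq1$. The constants below do not depend on $T$.

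Put $\bar w:=\zeta_3w_*$. By \eqref{prof_grad} and \eqref{prof_decay}, $w_*$ and $\nabla w_*$ are bounded up to $t=0$ outside any neighbourhood of $x=0$. Hence the error
$$
\mathcal E:=\mathcal N(\bar w)-(0,1)-\partial_t\bar w+A\Delta\bar w
$$
is bounded, and $[\mathcal E]\leq CT^{\frac12+\gamma}$. Write
$$
\mathcal N(\bar w+h)=\mathcal N(\bar w)+\bar{\mathcal L}h+\mathcal Q(h),
$$
where $\bar{\mathcal L}$ is the linearization at $\bar w$. It coincides with $\mathcal L$ on the support of $\zeta_2$ and has bounded coefficients on the support of $1-\zeta_0$.

Let $f$ be defined on $]-T,0[\times\Omega$, with $[f]<\infty$, and extend it by zero. Using the Neumann semigroup in the second term, put
$$
\mathcal Hf(t):=\zeta_2\,\mathcal R(\zeta_1f)(t)+(1-\zeta_0)\int_{-T}^te^{(t-t')A\Delta}(1-\zeta_1)f(t')\,dt'.
$$
By Proposition \ref{prop_lin} and \eqref{heat}, the function $h=\mathcal Hf$ satisfies the Neumann condition, and
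\begin{equation}
\label{h}
|h|\leq C[f],\qquad|\nabla h|+\varrho^{-1}|h|\leq C|t|^{-\gamma}[f].
\end{equation}
Since $\zeta_2\zeta_1+(1-\zeta_0)(1-\zeta_1)=1$, we have
$$
(\partial_t-A\Delta-\bar{\mathcal L})\mathcal Hf=f+\mathcal Kf.
$$
Here $\mathcal Kf$ consists of the commutators with $\zeta_2$ and $\zeta_0$, and of $-\bar{\mathcal L}$ applied to the second term of $\mathcal Hf$. These are expressions of order at most one with bounded coefficients. So $|\mathcal Kf|\leq C|t|^{-\gamma}[f]$, and hence $[\mathcal Kf]\leq C\sqrt T\,[f]$.

If $[f_1],[f_2]\leq1$, then \eqref{h} and the bound $e^{\bar\psi-\bar\phi}\leq C\varrho^{-2}$ give
$$
|\mathcal Q(\mathcal Hf_1)-\mathcal Q(\mathcal Hf_2)|\leq C|t|^{-2\gamma}[f_1-f_2].
$$
Thus $f\mapsto\mathcal Q(\mathcal Hf)$ has Lipschitz constant $CT^{\frac12-\gamma}$ on the unit ball. For small $T$, the map
$$
f\mapsto\mathcal E-\mathcal Kf+\mathcal Q(\mathcal Hf)
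$$
is therefore a contraction of this ball into itself. If $f$ is its fixed point, then $w=\bar w+\mathcal Hf$ solves \eqref{log}.

The functions $w$ and $\nabla w$ are bounded away from $t=0$. Since $A$ is triangular, the scalar $L^p$ and Schauder estimates \cite{LSU}, applied first to $\phi$ and then to $\psi$, show that $w$ is smooth on $]-T,0[\times\bar\Omega$. We replace $T$ by $T/2$ and put $(u,v)=(e^\psi,e^\phi)$. The required bounds follow from \eqref{h}, because $\bar w-w_*$ and its gradient are bounded. \hfill\qed

\section{Proofs of Theorems \ref{thm_main} and \ref{thm_fb}}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Take $K^2=6/\eps_0$. Since $d\geq3$, the condition $\chi\geq K/\sqrt d$ implies $\eps\leq\eps_0$. Apply Theorems \ref{thm_prof} and \ref{thm_loc}, and translate in space and time. Assertion (\textit{i}) follows from \eqref{ss} and \eqref{prof_decay}. By \eqref{prof_grad},
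$$
|\chi\nabla\log v|\leq C_0\chi^2\frac{d-2}{|x-x_0|}+C(T-t)^{-\gamma}.
$$
Hardy's inequality, applied after a cut-off near $x_0$, gives
$$
(d-2)^2\big\||x-x_0|^{-1}\varphi\big\|_2^2\leq8\|\nabla\varphi\|_2^2+C\|\varphi\|_2^2,\qquad\varphi\in W^{1,2}(\Omega).
$$
Since $2\gamma<1$, assertion (\textit{ii}) holds with $K'=16C_0^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_fb}]
(\textit{i}) Fix $\frac d2<p<\frac2{\sqrt\delta}$, and put $b=\chi\nabla\log v$, $\varphi=u^{p/2}$. Multiplying the first equation in \eqref{ks} by $u^{p-1}$, we obtain
\begin{align*}
\frac{d}{dt}\|\varphi\|_2^2+\frac{4(p-1)}p\|\nabla\varphi\|_2^2&=2(p-1)\int_\Omega\varphi\,b\cdot\nabla\varphi\\
&\leq2(p-1)\big(\sqrt\delta\|\nabla\varphi\|_2+\sqrt g\|\varphi\|_2\big)\|\nabla\varphi\|_2.
\end{align*}
Since $\sqrt\delta<2/p$, Young's inequality and Gronwall's lemma show that $\|u(t)\|_p$ is bounded on $[0,T[$.

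As $p>\frac d2$, Duhamel's formula bounds $\|\nabla v(t)\|_m$ for some $m>d$. Also, $v\geq e^{-T}\min v(0)$, so $\|b(t)\|_m$ is bounded. Fix $d<l<m$, and put $M(t):=\sup_{t'\leq t}\|u(t')\|_\infty$. Duhamel's formula for $u$, H\"older's inequality and conservation of mass give
$$
M(t)\leq\|u(0)\|_\infty+C\sup_{t'\leq t}\|(ub)(t')\|_l\leq C+CM(t)^{1-\frac1l+\frac1m}.
$$
Hence $M$ is bounded.

(\textit{ii}) Apply Theorem \ref{thm_main} with $\chi_1=\frac12$ and $\chi=K/\sqrt d$, where $d\geq4K^2$. The solution blows up, and $\delta=K'K^4/d^2$.
\end{proof}

The same choice of $\chi$ gives the upper bound in Theorem A(\textit{ii}). Theorem A(\textit{i}) is Theorem \ref{thm_main} with $\chi_1=\chi$, and Theorem A(\textit{iii}) is Theorem \ref{thm_fb}.

\end{document}
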